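\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Lower bounds for maximal functions]{Sharp and dimension-free lower bounds for maximal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the largest constant $A$ such that $\|Mf\|_p\ge A\|f\|_p$ for all nonnegative $f\in L^p(\R^n)$, where $M$ is a maximal operator over the shifts and dilates of a centrally symmetric convex body. For the uncentered operator over Euclidean balls we prove that $A=(\frac p{p-1})^{1/p}$ in every dimension. For an arbitrary body we show that the theorem of Ivanisvili, Jaye and Nazarov on uncentered and almost centered operators holds with a constant $A>1$ that depends neither on the body nor on the dimension. For the centered operator over Euclidean balls in $\R^n$, $n\ge3$, we show that $A>1$ if and only if $p<\frac n{n-2}$. We also prove that the known constant for parallelepipeds is sharp.
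\end{abstract}

\maketitle

\section{Maximal operators and statement of results}

\subsection{Shifts and dilates of a convex body}
Let $K=-K$ be a compact convex set in $\R^n$ with nonempty interior, and let $\mathcal K=\{y+rK: y\in\R^n,\ r>0\}$. Write $\av fS$ for the average of $f$ over $S$. For $\lambda\in[0,1]$ and $p\in(1,\infty)$ put
\[
M_\lambda f(x)=\sup\big\{\av f{y+rK}:\ r>0,\ x\in y+\lambda rK\big\},\qquad
A(K,p,\lambda)=\inf_{f}\frac{\|M_\lambda f\|_p}{\|f\|_p},
\]
where $f$ runs over the nonzero nonnegative functions in $L^p(\R^n)$. The operator is uncentered for $\lambda=1$, centered for $\lambda=0$, and almost centered in between.

Answering a question of Lerner, Ivanisvili, Jaye and Nazarov \cite{IJN} proved that $A(K,p,\lambda)\ge1+\eps(n,p,\lambda)>1$ whenever $\lambda>0$. Their proof rests on the Besicovitch covering lemma, so their $\eps$ is exponentially small in $n$, and they left the true dependence on the dimension open. Their method was taken further in \cite{PD,L2}, but we know of no improvement of this dependence. Our first result gives the exact constant for balls.

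\begin{theorem}\label{t:ball}
Let $K$ be a Euclidean ball, or any ellipsoid, in $\R^n$, $n\ge1$, and let $1<p<\infty$. Then
\begin{equation}\label{e:sharp}
\|M_1f\|_p\ge\Big(\frac p{p-1}\Big)^{1/p}\|f\|_p\quad\text{for all }f\ge0,\ f\in L^p(\R^n),
\end{equation}
and the constant is the best possible.
\end{theorem}

We deduce \eqref{e:sharp} from the inequality
\begin{equation}\label{e:sun}
\int_{\{M_1f>t\}}f\le t\,|\{M_1f>t\}|,\qquad t>0,\quad 0\le f\in C_c(\R^n).
\end{equation}
With a dimensional constant, inequalities of this kind go back to Stein \cite{S}. For $n=1$, \eqref{e:sun} is a form of F.~Riesz's rising sun lemma, and \eqref{e:sharp} is due to Lerner \cite{L1}. A rising sun lemma for rectangles was found in \cite{KLS}. Our proof for balls selects no covering. It uses the fact that the Newtonian kernel, evaluated at the distance to a closed set, is subharmonic off that set.

For general bodies we remove the dimension from the theorem of \cite{IJN}, in its whole range of parameters.

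\begin{theorem}\label{t:free}
There is an absolute constant $c>0$ with the following property. For every $n\ge1$, every $K\subset\R^n$ as above, $1<p<\infty$ and $0<\lambda\le1$,
\begin{align}
A(K,p,1)^p&\ge\frac12+\frac12\sqrt{1+\frac1{(p-1)^2}},\label{e:a}\\
A(K,p,\lambda)^p&\ge1+\Big(\frac{c\lambda^4}{q^3}\Big)^q,\qquad q=\max\{p,2\},\label{e:b}
\end{align}
and
\begin{equation}\label{e:c}
\frac\lambda{1+\lambda}\cdot\frac p{p-1}\le A(K,p,\lambda)^p\le\frac p{p-1}.
\end{equation}
\end{theorem}

Thus no body has a larger constant than the ball. The bound \eqref{e:b} is also explicit in $\lambda$, whereas the dependence on $\lambda$ in \cite{IJN} comes from a compactness argument.

We have not been able to decide whether \eqref{e:sharp} holds for every $K$, for instance for the cube. By \eqref{e:c}, the gap in $A(K,p,1)^p$ is at most a factor of $2$. The Remark in Section~\ref{s:unc} shows that the gap tends to zero as $n\to\infty$ for the unit balls of $\ell_s^n$, $1\le s<\infty$.

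\subsection{The centered operator}
For $n=1$ and $p<2$, Ivanisvili and Zbarsky \cite{IZ} proved that $A(K,p,0)>1$. This was extended to all $p$ by P\'erez L\'azaro \cite{PL} for $n=1$ and by Zbarsky \cite{Z} for $n=1,2$. For $n\ge3$ the inequality was known for $p$ close to $1$. For balls it fails when $p>\frac n{n-2}$, because $M_0$ then has fixed points in $L^p$ (Korry \cite{Ko}). The exact range for balls was asked for in \cite{IZ}, and the next theorem determines it.

\begin{theorem}\label{t:cen}
Let $n\ge3$. Then $A(K,p,0)>1$ for every $K$ and every $1<p<\frac n{n-2}$. If $K$ is an ellipsoid, then $A(K,p,0)=1$ for all $p\ge\frac n{n-2}$.
\end{theorem}

\subsection{Parallelepipeds}
For a family $\mathcal Q$ of convex bodies let $M_{\mathcal Q}f(x)=\sup_{x\in S\in\mathcal Q}\av fS$. When $\mathcal Q$ consists of all parallelepipeds with edges parallel to the vectors of a fixed basis, it is shown in \cite[Corollary 1]{IJN} that $\|M_{\mathcal Q}f\|_p\ge(\frac p{p-1})^{1/p}\|f\|_p$. The authors ask whether this can be improved.

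\begin{theorem}\label{t:par}
For this family the constant $(\frac p{p-1})^{1/p}$ is the best possible for all $n\ge1$ and $1<p<\infty$, even among indicator functions.
\end{theorem}

The lower bounds of Theorems~\ref{t:ball} and~\ref{t:free} are proved in Sections~\ref{s:ball}--\ref{s:almost}, and Theorem~\ref{t:cen} in Section~\ref{s:cen}. A single example in Section~\ref{s:ex} gives the sharpness in Theorem~\ref{t:ball}, the upper bound in \eqref{e:c}, and Theorem~\ref{t:par}.

\section{The uncentered operator and Euclidean balls}\label{s:ball}

\subsection{An identity on level sets}
In this subsection $K$ and $\lambda\in(0,1]$ are arbitrary. Let $\|\cdot\|$ be the norm with unit ball $K$, let $z$ be a random vector uniformly distributed in $K$, and set
\[
T_rf(x)=\E f(x+rz)=\av f{x+rK}.
\]
All the maximal operators in this paper are sublinear and bounded on $L^p$, hence continuous on $L^p$. So in proving lower bounds we may assume that $0\le f\in C_c(\R^n)$.

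Then $F=M_\lambda f$ is bounded and uniformly continuous, tends to zero at infinity, and satisfies $F\ge f$. For $t>0$ the set $\Omega_t=\{F>t\}$ is open and bounded. Put
\[
d(x)=\min_{a\notin\Omega_t}\|x-a\|.
\]
This function is Lipschitz, and for almost every $x$ we have $|\nabla d(x)\cdot w|\le\|w\|$ for all $w$. The set $x+d(x)K$ contains a point at which $F\le t$, and therefore
\begin{equation}\label{e:touch}
T_{d(x)/\lambda}f(x)\le t\qquad\text{for all }x\in\Omega_t.
\end{equation}
The following change of variables takes the place of a covering lemma.

\begin{lemma}\label{l:id}
Let $\Omega\subset\R^n$ be bounded and open, and let $d$ be a Lipschitz function on $\R^n$ that vanishes outside $\Omega$. Then for every $g\in C(\R^n)$ and every $w\in\R^n$,
\[
\int_\Omega g(x)\,dx=\int_\Omega g\big(x+d(x)w\big)\big(1+\nabla d(x)\cdot w\big)\,dx.
\]
\end{lemma}

\begin{proof}
We may assume $w\neq0$. Take $y\perp w$ and a component $(\alpha,\beta)$ of $\{s:y+sw\in\Omega\}$. The Lipschitz function $\tau(s)=s+d(y+sw)$ fixes $\alpha$ and $\beta$. By the fundamental theorem of calculus, whether or not $\tau$ is monotone,
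\[
\int_\alpha^\beta g(y+\tau(s)w)\,\tau'(s)\,ds=\int_\alpha^\beta g(y+sw)\,ds.
\]
For almost every $(y,s)$ we have $\tau'(s)=1+\nabla d(y+sw)\cdot w$. Sum over the components and integrate in $y$.
\end{proof}

Take $g=f$ and $w=z/\lambda$, and average over $z$. Since $1+\nabla d\cdot w\le1+1/\lambda$, inequality \eqref{e:touch} gives
\begin{equation}\label{e:weak}
\int_{\Omega_t}f\le\Big(1+\frac1\lambda\Big)t|\Omega_t|.
\end{equation}
By Tonelli's theorem,
\begin{equation}\label{e:layer}
\int_0^\infty t^{p-2}\int_{\Omega_t}f\,dx\,dt=\frac1{p-1}\int fF^{p-1}\ge\frac{\|f\|_p^p}{p-1},
\qquad
\int_0^\infty t^{p-1}|\Omega_t|\,dt=\frac{\|F\|_p^p}p.
\end{equation}
Together these prove the lower bound in \eqref{e:c}.

\subsection{The proof of inequality \eqref{e:sharp}}
After a linear change of variables, $K$ is the Euclidean unit ball. In this case, for $\lambda=1$, the factor $2$ in \eqref{e:weak} can be removed.

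\begin{lemma}\label{l:sun}
Let $\Omega\subset\R^n$ be bounded and open, and let $d(x)$ be the Euclidean distance from $x$ to $\R^n\setminus\Omega$. Suppose that $g\in C(\R^n)$ and
\[
U(x):=\int_{B(x,d(x))}g\le0\qquad\text{for all }x\in\Omega.
\]
Then $\int_\Omega g\le0$.
\end{lemma}

By \eqref{e:touch}, the lemma applies to $\Omega=\Omega_t$ and $g=f-t$. Its conclusion is then \eqref{e:sun}, and \eqref{e:sharp} follows from \eqref{e:layer}.

\begin{proof}[Proof of Lemma~\ref{l:sun}]
The function $u(x,r)=\int_{B(x,r)}g$ is $C^1$ for $r>0$, with
\[
\nabla_xu=r^{n-1}\int_{S^{n-1}}g(x+r\omega)\,\omega\,d\omega,\qquad
\partial_ru=r^{n-1}\int_{S^{n-1}}g(x+r\omega)\,d\omega.
\]
Here $d\omega$ is the surface measure (the counting measure if $n=1$). Hence $U(x)=u(x,d(x))$ is locally Lipschitz in $\Omega$. Since $|\nabla d|=1$ a.e.\ in $\Omega$, the chain rule gives
\begin{equation}\label{e:chain}
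d^{1-n}\,\nabla d\cdot\nabla U=\int_{S^{n-1}}g\big(x+d(x)\omega\big)\big(1+\nabla d(x)\cdot\omega\big)\,d\omega\qquad\text{a.e.\ in }\Omega.
\end{equation}
In particular, the left side is bounded. Integrating over $\Omega$ and using Lemma~\ref{l:id} for each $\omega$, we get
\begin{equation}\label{e:flux}
|S^{n-1}|\int_\Omega g=\int_\Omega d^{1-n}\,\nabla d\cdot\nabla U.
\end{equation}

Let $\Phi(r)=-\int_1^rs^{1-n}\,ds$. This function is decreasing, and $\Phi(|x-a|)$ is harmonic in $x\ne a$. Therefore
\[
V(x):=\Phi(d(x))=\max_{a\notin\Omega}\Phi(|x-a|)
\]
is subharmonic in $\Omega$. It is also locally Lipschitz there, with $\nabla V=-d^{1-n}\nabla d$. Consequently $\int\nabla V\cdot\nabla\varphi\le0$ for every Lipschitz $\varphi\ge0$ with compact support in $\Omega$.

Since $|U|\le Cd^n$, we may take $\varphi=(-U-\eps)_+$ with any $\eps>0$. This yields
\[
\int_{\{U<-\eps\}}d^{1-n}\,\nabla d\cdot\nabla U\le0.
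\]
By \eqref{e:chain} and dominated convergence, the same holds for the integral over $\{U<0\}$. By hypothesis the rest of $\Omega$ is the set $\{U=0\}$, on which $\nabla U=0$ a.e. So the right side of \eqref{e:flux} is nonpositive.
\end{proof}

\section{The uncentered operator and general convex bodies}\label{s:unc}

Here we prove \eqref{e:a}. Let $\lambda=1$ and fix $t>0$. For $x\in\Omega_t$ write
\[
Y=x+d(x)z,\qquad J=1+\nabla d(x)\cdot z\in[0,2].
\]
Lemma~\ref{l:id} says that $\int_{\Omega_t}g=\int_{\Omega_t}\E[g(Y)J]\,dx$ for continuous $g$. Inequality \eqref{e:touch} says that $\E(f(Y)-t)_+\le\E(t-f(Y))_+$. Hence
\begin{equation}\label{e:two}
\int_{\Omega_t}(f-t)_+\le2\int_{\Omega_t}\E(t-f(Y))_+\,dx.
\end{equation}

We want to put the weight $J$ back on the right side, so we need to know that $J$ is rarely small. By Brunn's theorem, a nonzero linear functional of $z$ has an even density which is nonincreasing on $[0,\infty)$. Thus the law of $J-1$ is a mixture of uniform laws on intervals $[-b,b]$ with $b\le1$. The average of a convex function over $[-b,b]$ is nondecreasing in $b$, so for every $s>0$
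\[
\E(s-J)_+\le\frac12\int_0^2(s-u)_+\,du\le\frac{s^2}4.
\]
Since $f\ge0$, we have $s(t-f(Y))_+\le J(t-f(Y))_++t(s-J)_+$. Inserting this into \eqref{e:two} and applying Lemma~\ref{l:id} again, we obtain
\[
\int_{\Omega_t}(f-t)_+\le\frac2s\int_{\Omega_t}(t-f)_++\frac s2\,t|\Omega_t|
\le\frac2s\,t\,|\{f<t<F\}|+\frac s2\,t|\Omega_t|.
\]
Normalize $\|f\|_p=1$ and put $a=\|F\|_p^p$. Multiplication by $pt^{p-2}$ and integration in $t$ give
\[
\frac1{p-1}\le\frac2s(a-1)+\frac s2\,a.
\]
The infimum of the right side over $s>0$ is $2\sqrt{a(a-1)}$. Solving for $a$ gives \eqref{e:a}.

\subsection*{Remark}
Let $\sigma(K)$ be the supremum of $\E(e\cdot z)^2$ over the vectors $e$ with $|e\cdot y|\le1$ for all $y\in K$. Fix $1<q<\min\{p,2\}$ and let $q'=q/(q-1)>2$. By Lemma~\ref{l:id}, \eqref{e:touch} and H\"older's inequality,
\[
\int_{\Omega_t}(f-t)\le\int_{\Omega_t}\E\big[f(Y)J^{1/q}(J-1)_+\big]\,dx
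\le\Big(\int_{\Omega_t}f^q\Big)^{1/q}\big(\sigma(K)|\Omega_t|\big)^{1/q'}.
\]
Integrate against $t^{p-2}=t^{(p-q-1)/q}\,t^{(p-1)/q'}$ and use H\"older's inequality in $t$. The right side contributes at most $\sigma(K)^{1/q'}\|F\|_p^p/(p-q)$, so
\[
A(K,p,1)^p\ge\frac p{p-1}\Big(1+\frac p{p-q}\,\sigma(K)^{1/q'}\Big)^{-1}.
\]
For the unit ball of $\ell_s^n$, $1\le s<\infty$, we have $\E(e\cdot z)^2=|e|^2\,\E z_1^2\le C_s|e|^2n^{-2/s}$, whence $\sigma(K)\le C_sn^{-2/\max\{s,2\}}$. In view of \eqref{e:c}, for these bodies $A(K,p,1)^p\to\frac p{p-1}$ as $n\to\infty$.

\section{The almost centered operator}\label{s:almost}

In this section we prove \eqref{e:b}. We use Bourgain's theorem \cite{B}: there is an absolute constant $B\ge1$ such that $\|M_0g\|_2\le B\|g\|_2$ for every $n$, every symmetric convex body in $\R^n$, and every $g\ge0$. Since $(M_0g)^{p/2}\le M_0(g^{p/2})$, the same bound holds in $L^p$ for $p\ge2$. By Lemma~\ref{l:transfer} in the Appendices, it also holds for $\sup_rT_r^k$, uniformly in $k$.

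If $p<2$, then $M_\lambda(f^{p/2})\le(M_\lambda f)^{p/2}$, so $A(K,p,\lambda)^p\ge A(K,2,\lambda)^2$. We may therefore assume $p\ge2$. Decreasing $\lambda$ by a factor of at most $2$, we may also assume that $\lambda=1/j$ with $j$ an integer.

Put $h=F-f\ge0$. Since $F^p\ge f^p+h^p$ and $F\ge f$, it suffices to show that
\begin{equation}\label{e:goal}
\|F\|_p\le Cp^3j^4\|h\|_p
\end{equation}
with an absolute constant $C$.

Let $L\ge2$ be an integer to be chosen, let $\theta=1-L^{-2}$, and define
\[
R_r=(1-\theta)\sum_{k\ge0}\theta^kT_r^k,\qquad
H=\sup_{r>0}R_rT_rh+\sup_{r>0}R_r^2T_rh,\qquad G=L^{-2}F+H.
\]
The functions $H$ and $G$ are bounded and uniformly continuous. The operators $R_rT_r$ and $R_r^2T_r$ are convex combinations of powers of $T_r$, with coefficients independent of $r$. Hence
\begin{equation}\label{e:H}
\|H\|_p\le2B\|h\|_p.
\end{equation}

\begin{lemma}\label{l:W}
Let $W=4j^2L\,M_0G+L^2M_0H+M_0h$. Then $\int_{\Omega_t}(F-t)\le\int_{\Omega_t}W$ for every $t>0$.
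\end{lemma}

We first derive \eqref{e:goal} from the lemma. Integration against $t^{p-2}\,dt$ gives $\frac1p\int F^p\le\int WF^{p-1}$, so $\|F\|_p\le p\|W\|_p$. Take $L=\lceil8Bpj^2\rceil$. By \eqref{e:H},
\[
\|F\|_p\le\frac{4Bpj^2}L\|F\|_p+p\big(8j^2LB^2+2L^2B^2+B\big)\|h\|_p\le\frac12\|F\|_p+4pL^2B^2\|h\|_p.
\]
As $\|F\|_p<\infty$, this proves \eqref{e:goal}.

\begin{proof}[Proof of Lemma~\ref{l:W}]
We begin by showing that $R_rF$ and $R_r^2F$ vary slowly. Let $\|v\|\le r/j$. By the definition of $M_\lambda$ we have $T_rf(x)\le F(x+v)$, that is,
\[
T_rF(x)\le F(x+v)+T_rh(x)\qquad\text{for all }x.
\]
Apply the positive convolution operator $R_r$ and use $R_r=(1-\theta)I+\theta R_rT_r$. This gives
\begin{equation}\label{e:res}
R_rF(x)\le L^{-2}F(x)+\theta R_rF(x+v)+R_rT_rh(x).
\end{equation}
For $v=0$ we get
\begin{equation}\label{e:super}
R_rF\le F+L^2R_rT_rh\le F+L^2H.
\end{equation}
For general $v$, \eqref{e:res} shows that $R_rF(x)-R_rF(x+v)\le L^{-2}F(x)+R_rT_rh(x)\le G(x)$. Applying $R_r$ once more and using the first inequality in \eqref{e:super}, we find
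\[
R_r^2F(x)-R_r^2F(x+v)\le L^{-2}R_rF(x)+R_r^2T_rh(x)\le G(x).
\]
So if $\phi$ is $R_rF$ or $R_r^2F$, then $|\phi(x)-\phi(y)|\le G(x)+G(y)$ whenever $\|x-y\|\le r/j$. We use this for consecutive points of the chain $x+\frac{ir}jz$, $0\le i\le m$. Since $\E G(x+\frac{ir}jz)\le M_0G(x)$ for each $i$,
\begin{equation}\label{e:osc}
\E\Big|\phi\Big(x+\frac{mr}jz\Big)-\phi(x)\Big|\le2m\,M_0G(x),\qquad m=1,2,\dots
\end{equation}

Now let $z^{(1)},z^{(2)},\dots$ be independent copies of $z$. Let $\kappa$ be independent of them, with $\mathbb P(\kappa=k)=(1-\theta)\theta^k$ for $k\ge0$, and put $Z=z^{(1)}+\dots+z^{(\kappa)}$. Then $\E\|Z\|<\infty$, $\E Z=0$ and $\E F(x+rZ)=R_rF(x)$. The summands are exchangeable and $R_r^2=(1-\theta)^2\sum_{k\ge1}k\theta^{k-1}T_r^{k-1}$, so
\begin{equation}\label{e:moment}
\begin{split}
\E\big[Z\,F(x+rZ)\big]&=(1-\theta)\sum_{k\ge1}k\theta^k\,\E\big[z\,T_r^{k-1}F(x+rz)\big]\\
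&=(L^2-1)\,\E\big[z\,\big(R_r^2F(x+rz)-R_r^2F(x)\big)\big].
\end{split}
\end{equation}

Apply Lemma~\ref{l:id} with $g=F-t$ and $w=Z/L$, and take expectations. With $r=r(x)=d(x)/L$, the result is
\begin{equation}\label{e:split}
\int_{\Omega_t}(F-t)=\int_{\Omega_t}\big(R_rF(x)-t\big)\,dx+\int_{\Omega_t}\frac1L\,\nabla d(x)\cdot\E\big[Z\,F(x+rZ)\big]\,dx.
\end{equation}
We estimate both integrands at a fixed $x$, so that $r$ is a fixed number. Since $|\nabla d\cdot z|\le1$, formulas \eqref{e:moment} and \eqref{e:osc} with $m=j$ bound the second integrand by $2jL\,M_0G(x)$.

For the first integrand put $\rho=jd(x)=jLr$. We use \eqref{e:touch}, then \eqref{e:super}, and then \eqref{e:osc} with $m=j^2L$:
\begin{align*}
t\ge T_\rho F(x)-T_\rho h(x)&\ge T_\rho R_rF(x)-L^2M_0H(x)-M_0h(x)\\
&\ge R_rF(x)-2j^2L\,M_0G(x)-L^2M_0H(x)-M_0h(x).
\end{align*}
Thus the two integrands in \eqref{e:split} add up to at most $W(x)$.
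\end{proof}

\section{The centered operator}\label{s:cen}

We turn to Theorem~\ref{t:cen}. In this section $n\ge3$, $M=M_0$, and constants may depend on $K$. We follow the scheme of \cite{IZ,Z}, in which one shows that a high iterate $M^k$ increases the norm. The additional ingredient is the next estimate, a version of the weak Harnack inequality for superharmonic functions that needs only finitely many iterations.

\begin{lemma}\label{l:harnack}
There is $c=c(K)>0$ such that for every $\delta\in(0,1)$ there is an integer $k$ with the following property. If $S\in\mathcal K$, $E\subset S$ is measurable and $|E|\ge\delta|S|$, then $M^k\chi_E\ge c\,\delta^{1-2/n}$ on $S$.
\end{lemma}

Assume the lemma for the moment. Let $0\le f\in C_c(\R^n)$, $E=\{f>t\}$ and $D=\{M_1\chi_E>\delta\}$. Apply \eqref{e:weak}, with $\lambda=1$ and at the level $\delta$, to nonnegative functions in $C_c(\R^n)$ increasing to $\chi_E$. This gives $|E|\le2\delta|D|$. Every point of $D$ lies in some $S\in\mathcal K$ with $|E\cap S|>\delta|S|$, so by the lemma
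\[
\big|\{M^kf\ge c\,\delta^{1-2/n}t\}\big|\ge\frac1{2\delta}\,|\{f>t\}|.
\]
Integrating against $pt^{p-1}\,dt$, we obtain
\[
\|M^kf\|_p^p\ge\tfrac12c^p\,\delta^{\,p(n-2)/n-1}\|f\|_p^p.
\]
If $p<\frac n{n-2}$, we can fix $\delta$, and with it $k$, so that $\|M^kf\|_p\ge2\|f\|_p$ for all $f$.

We finish as in \cite{IZ}. Let $C_p$ be the norm of $M$ on $L^p$. By sublinearity,
\[
\|f\|_p\le\|M^kf-f\|_p\le\sum_{i=0}^{k-1}\|M^{i+1}f-M^if\|_p\le\|Mf-f\|_p\sum_{i=0}^{k-1}C_p^i.
\]
Since $\|Mf\|_p^p\ge\|f\|_p^p+\|Mf-f\|_p^p$, it follows that $A(K,p,0)>1$.

\begin{proof}[Proof of Lemma~\ref{l:harnack}]
After shifting, dilating and shrinking $E$, we may assume that $S=K$ and $|E|=\delta|K|$. Put $r=\delta^{1/n}$ and $N=\lceil r^{-2}\rceil$. By Lemma~\ref{l:llt} in the Appendices, $T_r^i\chi_E\le C|E|r^{-n}i^{-n/2}=C|K|\,i^{-n/2}$ for $i\ge1$. As $n\ge3$, there is $C_0=C_0(K)\ge1$ such that
\[
w_m:=\sum_{i=0}^mT_r^i\chi_E\le C_0\qquad\text{for all }m\ge0.
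\]

We claim that $w_m\le C_0M^m\chi_E$ a.e. This is clear for $m=0$. Suppose it holds for $m$. Almost everywhere on $E$ we have $M^{m+1}\chi_E\ge1$, which gives the claim for $m+1$ there. Outside $E$ we have $w_{m+1}=T_rw_m\le C_0M^{m+1}\chi_E$. The claim is proved.

For $i\le N$, the kernel of $T_r^i$ is a probability measure with second moment $ir^2\,\E|z|^2\le2\,\E|z|^2$. By Chebyshev's inequality there is $R=R(K)$ such that $\int_{RK}T_r^i\chi_E\ge|E|/2$ for all these $i$. Hence
\[
\int_{RK}M^N\chi_E\ge\frac{N|E|}{2C_0}\ge\frac{|K|}{2C_0}\,\delta^{1-2/n}.
\]
For $x\in K$ the body $x+(R+1)K$ contains $RK$. So the lemma holds with $k=N+1$.
\end{proof}

It remains to prove the second assertion of Theorem~\ref{t:cen}. We may take $K$ to be the Euclidean ball. The function $u=\min\{1,|x|^{2-n}\}$ is superharmonic, so $Mu=u$. As observed in \cite{Ko,IJN}, this settles the case $p>\frac n{n-2}$, in which $u\in L^p$.

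For $p=\frac n{n-2}$ take $f=u\chi_{\{|x|\le R\}}$ with $R>1$. Then $Mf\le u$ everywhere, and $Mf(x)\le CR^2|x|^{-n}$ for $|x|>2R$. Therefore
\[
\|Mf\|_p^p-\|f\|_p^p\le\int_{R<|x|<2R}|x|^{-n}\,dx+C\int_{|x|>2R}R^{2p}|x|^{-np}\,dx.
\]
The right side is finite and does not depend on $R$, while $\|f\|_p\to\infty$ as $R\to\infty$. Hence $A(K,p,0)=1$.

\section{Cantor sets and the upper bound}\label{s:ex}

Let $\ell(x)=x_1+\dots+x_n$. For a convex body $S$, let $w(S)$ be the length of the interval $\ell(S)$.

\begin{lemma}\label{l:ex}
Let $\mathcal Q$ be a family of convex bodies such that $M_{\mathcal Q}$ is bounded on $L^p(\R^n)$, and suppose that $w(S)\ge c_0\diam S$ for some $c_0>0$ and all $S\in\mathcal Q$. Then
\[
\inf_{0<|E|<\infty}\frac{\|M_{\mathcal Q}\chi_E\|_p^p}{|E|}\le\frac p{p-1}.
\]
\end{lemma}

The family $\mathcal K$ satisfies the hypotheses, and $M_\lambda\le M_1=M_{\mathcal K}$. This completes the proofs of Theorems~\ref{t:ball} and~\ref{t:free}. The boxes with edges parallel to the axes satisfy them with $c_0=1$, and Theorem~\ref{t:par} follows by a linear change of variables.

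The example transplants an $N$-adic martingale with $N$ large. Sharp lower bounds for dyadic-like operators were obtained in \cite{MNS}. Martingales on widely separated scales were recently used in \cite{Ma,CHMNW} to compute operator norms of maximal functions.

\begin{proof}[Proof of Lemma~\ref{l:ex}]
Let $N$ be a large integer and $\theta=1-1/N$. Let $C_k\subset\R$ be the set of numbers whose fractional part has no zero among its first $k$ digits in base $N$. Put $E_k=\ell^{-1}(C_k)$. We claim that for every convex body $S$ and every integer $i\ge0$,
\begin{equation}\label{e:dens}
\av{\chi_{E_k}}S\le\theta^{k-i}\Big(1+\frac{2nN^{-i}}{w(S)}\Big).
\end{equation}
Let $\rho$ be the density of $\ell$ under the uniform distribution on $S$. By Brunn's theorem $\rho^{1/(n-1)}$ is concave on $\ell(S)$; for $n=1$, $\rho$ is constant there. So $\rho$ is unimodal and $\max\rho\le n/w(S)$, and its total variation is at most $2n/w(S)$. Each interval $I$ of the grid $N^{-i}\mathbb Z$ satisfies $|C_k\cap I|\le\theta^{k-i}|I|$. Hence $\int_{C_k}\rho\le\theta^{k-i}\sum_I|I|\sup_I\rho$, which gives \eqref{e:dens}.

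The complement of $C_k$ is a union of gaps. A gap of generation $j\in\{1,\dots,k\}$ is an interval $I$ of the grid $N^{-j}\mathbb Z$ on which the first zero digit is in place $j$. These gaps fill a proportion $\theta^{j-1}/N$ of $[0,1]$. For $s$ interior to such a gap, let $m\ge1$ be the least integer with $\dist(s,\partial I)\ge N^{-j-m}$, and set
\[
\psi(s)=\Big(1+\frac{2n}N\Big)\theta^{k-j-m-1}.
\]
Set $\psi=1$ on $C_k$. If $\ell(x)=s$ and a body $S\ni x$ meets $E_k$, then $w(S)\ge N^{-j-m}$. So \eqref{e:dens} with $i=j+m+1$ shows that $M_{\mathcal Q}\chi_{E_k}\le\psi\circ\ell$ a.e.

A given value $m\ge2$ occurs on a proportion at most $2N^{1-m}$ of the gap. Thus $\av{\psi^p}I\le\gamma_N\theta^{(k-j)p}$, where
\[
\gamma_N=\Big(1+\frac{2n}N\Big)^p\theta^{-2p}\Big(1+2\sum_{i\ge1}(N\theta^p)^{-i}\Big)\longrightarrow1\qquad(N\to\infty).
\]
Summing over the gaps, we get
\[
\int_0^1\psi^p\le\theta^k+\gamma_N\sum_{j=1}^k\frac{\theta^{j-1}}N\,\theta^{(k-j)p}\le\Gamma_N\theta^k,\qquad
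\Gamma_N=1+\frac{\gamma_N}{N\theta(1-\theta^{p-1})}.
\]
Note that $\Gamma_N\to\frac p{p-1}$ as $N\to\infty$.

It remains to cut off. For a positive integer $L$ let $Q=[0,L]^n$, $Q'=[-1,L+1]^n$ and $E=E_k\cap Q$. By periodicity,
\[
|E|=L^n\theta^k,\qquad\int_{Q'}(M_{\mathcal Q}\chi_E)^p\le(L+2)^n\,\Gamma_N\theta^k.
\]
Suppose that $S\in\mathcal Q$ contains a point $x\notin Q'$ and a point $y\in Q$. Then $\diam S\ge1$, and $S\cap Q'$ contains $y+(S-y)/\diam S$. So $w(S\cap Q')\ge c_0$, and \eqref{e:dens} with $i=0$, applied to $S\cap Q'$, gives
\[
M_{\mathcal Q}\chi_E\le\Big(1+\frac{2n}{c_0}\Big)\theta^k\,M_{\mathcal Q}\chi_{Q'}\qquad\text{outside }Q'.
\]
Altogether,
\[
\frac{\|M_{\mathcal Q}\chi_E\|_p^p}{|E|}\le\Big(1+\frac2L\Big)^n\big(\Gamma_N+C\theta^{k(p-1)}\big),
\]
with $C$ independent of $k$, $L$ and $N$. Let $k\to\infty$, then $L\to\infty$, and then $N\to\infty$.
\end{proof}

\section*{Appendices}

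The two facts below are standard, and we include their short proofs.

\subsection*{Iterated averages}
The first is an instance of Calder\'on's transference argument.

\begin{lemma}\label{l:transfer}
If $p\ge2$, $k\ge1$ and $g\ge0$ is continuous, then $\|\sup_{r>0}T_r^kg\|_p\le B\|g\|_p$, where $B$ is the constant in Bourgain's theorem.
\end{lemma}

\begin{proof}
The product $P=K\times\dots\times K$ is a symmetric convex body in $\R^{nk}$. For $y=(y_1,\dots,y_k)\in\R^{nk}$ write $\Sigma y=y_1+\dots+y_k$. Fix $a,R>0$ and $x\in\R^n$, and let $g_x(y)=g(x+\Sigma y)\chi_{(a+R)P}(y)$. If $y\in aP$ and $r\le R$, the average of $g_x$ over $y+rP$ is $T_r^kg(x+\Sigma y)$. Bourgain's theorem for $P$ gives
\[
\int_{aP}\Big(\sup_{r\le R}T_r^kg(x+\Sigma y)\Big)^p\,dy\le B^p\int_{(a+R)P}g(x+\Sigma y)^p\,dy.
\]
Integrating in $x$, we obtain $\|\sup_{r\le R}T_r^kg\|_p^p\le B^p(1+R/a)^{nk}\|g\|_p^p$. Let $a\to\infty$ and then $R\to\infty$.
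\end{proof}

\subsection*{Densities of sums}
The second is the upper bound in the local limit theorem.

\begin{lemma}\label{l:llt}
The density of a sum of $i\ge1$ independent copies of $z$ is at most $C(K)\,i^{-n/2}$.
\end{lemma}

\begin{proof}
The case $i=1$ is trivial. The function $\mu(\xi)=\E\cos(\xi\cdot z)$ is the characteristic function of $z$, and it belongs to $L^2$. We have $|\mu(\xi)|<1$ for $\xi\ne0$. Together with Taylor's formula at the origin and the Riemann--Lebesgue lemma, this gives $|\mu(\xi)|\le e^{-c\min\{|\xi|^2,1\}}$. So for $i\ge2$
\[
\int|\mu|^i\le\int e^{-ci|\xi|^2}\,d\xi+e^{-c(i-2)}\|\mu\|_2^2\le C\,i^{-n/2},
\]
and Fourier inversion finishes the proof.
\end{proof}

\end{document}
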